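# Shocks meeting a curved wall in three-dimensional potential flow: large data and sharp regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove local existence and uniqueness for an unsteady shock meeting a solid wall in three-dimensional potential flow. No smallness, symmetry or shock-strength condition is needed. Every steady planar normal shock persists for arbitrarily long times under sufficiently small perturbations. We also find the exact regularity at the foot of the shock: second derivatives of the potential grow like $|\mathcal K|\log(1/r)$, where $\mathcal K$ is an explicit curvature term. It follows that the full Sobolev regularity asserted in the earlier theorem of Fang, Huang, Xiang and Xiao cannot hold in general.

## 1. The problem and the results

### 1.1 Setting

Write $D=(\partial_t,\nabla)$. Potential flow is governed by
$$\partial_t\rho+\operatorname{div}(\rho v)=0,\qquad v=\nabla\Phi,\qquad \rho=P'\big(-\partial_t\Phi-\tfrac12|v|^2\big).\tag{1.1}$$
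Here $P$ is smooth on an open interval, $P',P''>0$, and $c^2=P'/P''$. This includes all polytropic gases.

Fix an integer $m\ge4$. The gas fills a domain $\mathcal D\subset\mathbb R^3$ whose boundary, the *wall*, is of class $C^{m+4}$. Let $d$ be the distance to the wall and $n=\nabla d$. We impose $v\cdot n=0$ on the wall.

As in [1], the upstream flow is a given solution $\Phi^-$ on $[0,T]\times\overline{\mathcal D}$. We take it of class $C^{m+4}$. Let $\Phi$ be the downstream potential and $\varphi=\Phi^--\Phi$. Brackets denote downstream ($+$) minus upstream ($-$) values. On the shock,
$$\varphi=0,\qquad G:=[\rho]\,\partial_t\varphi+[\rho v]\cdot\nabla\varphi=0.\tag{1.2}$$

Put $\mu=|\nabla\varphi|$, $\nu=\nabla\varphi/\mu$, $\sigma=-\partial_t\varphi/\mu$ and $q^\pm=v^\pm\cdot\nu-\sigma$. Then $G=0$ says that $\rho^+q^+=\rho^-q^-=:J$. The shock is *admissible* if $\mu>0$, $\nu$ points downstream, $0<q^+<c^+$ and $q^->c^-$. Since $q^--q^+=\mu$, admissibility gives $[\rho]>0$.

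The intersection of the shock and the wall is the *edge*. The slip conditions give $\nu\perp n$ there.

### 1.2 Previous results

Majda and Thomann [4] treated shocks away from walls. Yuan [5] treated a flat two-dimensional duct under symmetry assumptions. Fang, Xiang and Xiao [2] studied perturbed walls in two dimensions. Global results such as [3] concern quasi-one-dimensional models.

The strongest three-dimensional statement I know is Theorem 2.1 of Fang, Huang, Xiang and Xiao [1]. It concerns small $H^m$ perturbations ($m=s_0+1\ge4$) of a steady planar shock in a polytropic gas, with a nearly flat wall $x_3=W(x_1,x_2)$. It assumes
$$\partial_{x_2}W(x_1,0)=0,\qquad q_-\rho_+-q_+\rho_--\rho_+>0,\tag{1.3}$$
and asserts short-time existence of a solution that is $H^m$ up to the edge.

In steady two-dimensional aerodynamics, a logarithmic singularity at the foot of a shock on a curved wall was derived by local expansions by Zierep and Oswatitsch [7]; see also [8]. I know of no earlier existence theory for unsteady shocks with this singularity.

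### 1.3 New results

*Data of order $m$* consist of a downstream region and $(\Phi,\partial_t\Phi)|_{t=0}=(\Phi_0,\Phi_1)\in H^m_{\rm loc}\times H^{m-1}_{\rm loc}$ up to its boundary. Near the initial shock, which is admissible, the region is $\{\varphi_0\ge0\}$ for an $H^m$ extension $\varphi_0$ of $\varphi|_{t=0}$. We require the usual compatibility conditions at $t=0$:
$$\partial_n\partial_t^k\Phi=0\ \text{ on the wall},\qquad(\partial_t+\sigma\nu\cdot\nabla)^kG=0\ \text{ on the shock},\qquad 0\le k\le m-2.$$
The time derivatives are computed from (1.1).

A solution with an admissible shock is *regular* if $\Phi$ is $C^1$ on the closed downstream region, $D^2\Phi$ is locally bounded off the edge, and near the edge
$$D^2\Phi\in L^\infty_tL^6_x,\qquad d\,|D^2\Phi|\le C,\qquad |(D^2\Phi) Z|\le C|Z|\ \text{ whenever } Z\cdot D\varphi=Z\cdot Dd=0.\tag{1.4}$$
In particular, piecewise $C^{1,1}$ solutions are regular.

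**Theorem 1 (large data).** For any data of order $m$ there is a regular solution in a neighbourhood of $\{0\}\times\overline{\mathcal D}$ in $\{t\ge0\}$. Away from the edge, and up to the wall and the shock, $D^k\Phi\in L^\infty_tL^2_x$ locally for all $k\le m$.

Two regular solutions with the same Cauchy data near a point at time $t_0$ coincide near that point for $t\ge t_0$.

**Theorem 2 (all planar shocks, long times).** Let $(\rho_\pm,q_\pm)$ be any admissible steady planar normal shock. There is $\varepsilon_0>0$ with the following property. Let $T\ge1$ and $\mathcal D=\{x_3>W\}$. Take data of order $m$ on $\{\varphi_0\ge0\}$ with
$$\|W\|_{C^{m+4}}+\|D(\Phi^--q_-x_1)\|_{C^{m+3}}+\|\varphi_0-(q_--q_+)x_1\|_{H^m_{\rm ul}}+\|\Phi_1\|_{H^{m-1}_{\rm ul}}\le\varepsilon\le\varepsilon_0T^{-m-1},$$
where "ul" means uniformly local. Then a regular solution exists on $[0,T]$. Its shock is a graph $x_1=\mathcal X(t,x_2,x_3)$, and
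$$\|\mathcal X\|_{C^1}+\|D(\Phi-q_+x_1)\|_{L^\infty}+\sup_t\|D^2\Phi\|_{L^6_{\rm ul}}\le C_T\,\varepsilon .$$
Away from the edge, the perturbation is $O(\varepsilon)$ locally in $H^m$. The solution is unique among small regular solutions.

Let $\mathrm{II}=-\nabla^2d$ be the second fundamental form of the wall. On the edge define
$$\mathcal K=J\Big[\frac{\mathrm{II}(v,v)}{c^2}\Big]-2\,\mathrm{II}(\nu,[\rho v]).$$

**Theorem 3 (sharp regularity).**

(a) If, at some time, a solution has $\Phi(t)\in C^2$ and $\partial_t\Phi(t)\in C^1$ up to an edge point, then $\mathcal K=0$ at that point.

(b) The solutions of Theorems 1 and 2 satisfy, locally uniformly near the edge,
$$1+|D^2\Phi(t,x)|\asymp1+|\mathcal K(t,\bar x)|\log\frac1{|x-\bar x|},$$
where $\bar x$ is an edge point at time $t$ nearest to $x$. Thus $D^2\Phi\in L^\infty_tL^q_{\rm loc}$ for every $q<\infty$, and $D^2\Phi$ is unbounded wherever $\mathcal K\ne0$.

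**Theorem 4 (the singularity occurs).** For every admissible planar normal shock there are arbitrarily small, compactly supported perturbations for which no solution is $H^4$ up to the edge on any time interval. They can be chosen of any prescribed finite smoothness and order of compatibility, and with $\partial_{x_2}W(x_1,0)=0$. Hence Theorem 2.1 of [1] is false as stated.

Theorems 1 and 2 therefore both correct and extend [1]. They remove the two conditions (1.3) and the polytropic law. Theorem 1 removes smallness, and Theorem 2 removes the restriction to short times.

The downstream data have the same regularity as in [1]. We use a few more derivatives of the wall and of $\Phi^-$. As in [1], the data are $C^2$, so $\mathcal K=0$ at $t=0$ and the singularity forms afterwards.

The proof uses the hodograph transformation of [4], reflection across the wall as in [1, 2, 5, 6], and elliptic recovery of space derivatives from time derivatives as in [9]. The main new ingredient is Lemma 5, an energy estimate for coefficients that are not Lipschitz at the edge.

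## 2. Reduction to a model problem

Let $\Omega=\{y_1>0\}\subset\mathbb R^3$, $\Gamma=\partial\Omega$ and $Q=\Omega\cap\{y_3>0\}$. Greek indices run from $0$ to $3$, with $\partial_0=\partial_t$. Put $D'=(\partial_t,\partial_2,\partial_3)$ and $U=(u,Du)$. The variables $z,p,p'$ stand for $u,Du,D'u$.

The model problem, for $u$ even in $y_3$, is
$$\partial_\alpha(\mathcal L_{p_\alpha})-\mathcal L_z=f\ \text{ in }\Omega,\qquad\partial_1u-\Psi=g\ \text{ on }\Gamma.\tag{2.1}$$
The functions $\mathcal L(t,y,s,z,p)$ and $\Psi(t,y,s,z,p')$ are $C^{m+1}$ and invariant under $(y_3,p_3)\mapsto(-y_3,-p_3)$. They are evaluated at
$$s=(y_3^2+\delta^2)^{1/2},\qquad0\le\delta\le1 .$$
The physical problem has $\delta=0$ and $f=g=0$.

A *frozen pair* is a smooth pair $\mathcal L^0(p),\Psi^0(p')$ with this symmetry and with $\Psi^0(0)=0$, such that $\bar a=\mathcal L^0_{pp}(0)$ and $\bar b=\Psi^0_{p'}(0)$ are
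$$\bar a(p,p)=p_1^2+p_2^2+p_3^2-(p_0+Mp_1)^2,\qquad\bar b=\Big(\frac{\kappa+M}{1-M^2},0,0\Big),\qquad 0\le M<1,\ \ \kappa>0.\tag{2.2}$$

Given a centre $y^*\in\overline Q$, let $\mathcal B_r$ be the union of $B(y^*,r)\cap\overline\Omega$ and its mirror image in $y_3=0$. We call $(\mathcal L,\Psi)$ *$\varepsilon$-close on $\mathcal B_r$* if its $C^{m+1}$ distance from the frozen pair is at most $\varepsilon$. The distance is taken over $t\in[0,1]$, $y\in\mathcal B_r$, $0\le s-|y_3|\le1$, and $(z,p)$ in a fixed small ball. All cutoffs below are even in $y_3$.

**Charts at the edge.** Fix an edge point, and choose the unit of time so that $c^+=1$ there. Take boundary normal coordinates centred at this point. Thus $x_3=d$, the metric $\mathsf g$ has $\mathsf g_{i3}=\delta_{i3}$, and at the origin $\mathsf g=I$ and $\partial_{x_1}=\nu$.

Let the coordinates translate with the constant velocity $V=(v^+-q^+\nu)(0)$, which has $V^3=0$. Then (1.1) is the Euler–Lagrange equation of
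$$\Lambda(t,x,\xi)=\sqrt{\det\mathsf g}\;P\big(-\xi_0+V^i\xi_i-\tfrac12\mathsf g^{ij}\xi_i\xi_j\big),\qquad\xi=D\Phi .$$

In the next formulas, $\mu,\rho^\pm,q^\pm$ denote values at the origin. Set $y=(\varphi/\mu,x_2,x_3)$ and write $x_1=y_1+u(t,y)$. The downstream region becomes $Q$, we have $U=0$ at the origin, and
$$D\varphi=\mu\Big(e_1-\frac p{1+p_1}\Big).$$
Changing variables in the action turns (1.1) into the Euler–Lagrange equation of
$$\mathcal L=-\frac{1+p_1}{\mu^2\rho^+}\,\Lambda(t,x,D\Phi^--D\varphi).$$
The slip condition becomes $\partial_3u=0$ on $y_3=0$.

At the origin, $\Lambda_{\xi\xi}=-\rho^+\bar a$ with $M=q^+$. Moreover
$$(1+p_1)\Lambda\Big(\xi+\frac{\mu p}{1+p_1}\Big)=(1+p_1)\Lambda+\mu\Lambda_\xi\cdot p+\tfrac12\mu^2\Lambda_{\xi\xi}(p,p)+O(|p|^3).$$
Hence $\mathcal L_{pp}=\bar a$ there.

Next, $G=-[\Lambda_\xi]\cdot D\varphi/\sqrt{\det\mathsf g}$, and $-[\Lambda_\xi]=([\rho],0,0,0)$ at the origin. So, at $(t,x)=0$,
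$$G=\mu^2\rho^+\big(\bar a^{1\beta}p_\beta-\kappa p_0\big)+O(|p|^2),\qquad\kappa=\frac{[\rho]}{\mu\rho^+}>0 .$$
Solving $G=0$ for $p_1$ gives $p_1=\Psi$, with $\bar b$ as in (2.2). The constant $\kappa$ is positive for every admissible shock. This is why the second condition in (1.3) is not needed.

Now reflect across the wall. In $\mathsf g$ and in $\partial_\alpha\Phi^-$ for $\alpha\ne3$, replace $x_3$ by $s$. The function $\partial_3\Phi^-$ vanishes on the wall; replace it by $y_3\,(\partial_3\Phi^-/x_3)|_{x_3=s}$. The resulting pair has the required symmetry. Solutions on $Q$ with $\partial_3u=0$ on the wall correspond to even solutions of (2.1) with $\delta=0$.

The fields $\partial_t,\partial_2$ of this chart span the vectors $Z$ in (1.4). So (1.4) is equivalent to
$$DU\in L^\infty_tL^6_y,\qquad\partial_tU,\ \partial_2U,\ \omega\nabla U\in L^\infty,\qquad\text{where }\omega=\min(|y_3|,1).\tag{2.3}$$

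**Scaling.** Replace $u$ by $\lambda^{-1}u(\lambda t,\lambda y)$. This multiplies the arguments $(t,y,s,z)$ of $\mathcal L$ and $\Psi$ by $\lambda$. As $\lambda\to0$, the pair becomes $O(\lambda)$-close to a frozen pair on any fixed ball.

The rescaled data tend to zero in $H^m\times H^{m-1}$ on the part of that ball in $Q$. Indeed, $U$ vanishes at the origin and is Lipschitz at $t=0$, while for $k\ge3$ the $L^2$ norm of $D^ku$ scales by $\lambda^{k-5/2}$.

**Other charts.** Points off the edge lead to the same model.

- At a point off the wall, use Cartesian coordinates. After scaling, translate the chart to a centre with $y_3^*$ large, and add its mirror image.
- At a downstream point off the shock, omit the hodograph transformation. Take $V=v$, and let $u$ be $\Phi$ minus its first-order Taylor polynomial. Then $M=0$. Set $\Psi=p_0$, and translate to a centre with $y_1^*$ large, so that the chart does not meet $\Gamma$.

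## 3. Linear estimates

### 3.1 The energy estimate

Let $L=\partial_\alpha a^{\alpha\beta}\partial_\beta$ with $a$ symmetric. Let $B=\partial_1-b\cdot D'$ with $b=(b^0,b^2,b^3)$.

**Lemma 5.** There are $\eta,C_0>0$, depending only on $M$ and $\kappa$, with the following property. Suppose that $a^{13}=b^3=0$ on $\Gamma\cap\{y_3=0\}$, and that
$$\sup_t\|(a-\bar a,b-\bar b)\|_{W^{1,6}(\Omega)}\le\eta,\qquad|\partial_t(a,b)|+|\partial_2(a,b)|+\omega|\partial_1a|\le A .$$
Let $\Omega_t=\Omega$, or let $\Omega_t=\Omega\cap B(y^*,1+C_0(1-t))$. Then for $w\in H^2$ in space-time and $t\le1$,
$$\|Dw(t)\|_{L^2(\Omega_t)}^2\le C_A\Big(\|Dw(0)\|^2_{L^2(\Omega_0)}+\int_0^t\|Lw\|^2_{L^2(\Omega_\tau)}+\|Bw\|^2_{L^2(\Gamma\cap\overline{\Omega}_\tau)}\,d\tau\Big).$$

*Proof.* On $\Gamma$, the conormal derivative is
$$\partial_Nw:=a^{1\beta}\partial_\beta w=K\cdot D'w+a^{11}Bw,\qquad K^\gamma=a^{1\gamma}+a^{11}b^\gamma\quad(\gamma=0,2,3).$$
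By (2.2) and the embedding $W^{1,6}\subset C^{1/2}$, we have $K=(\kappa,0,0)+O(\eta)$ in $C^{1/2}_y$. Define
$$k(t,y_2)=\frac{K^2}{K^0}\Big|_{y_1=y_3=0},\qquad Y=\partial_t+k\partial_2,\qquad X=Y-\theta\omega\partial_1,$$
with $\theta>0$ small. The field $X$ is Lipschitz, and $Xa$ is bounded. Since $K^3=0$ on the edge,
$$\partial_Nw=K^0Yw+a^{11}Bw+O(\eta\,\omega^{1/2}|Dw|)\quad\text{on }\Gamma.\tag{3.1}$$

Put
$$\mathcal T^\alpha=(Xw)\,a^{\alpha\beta}\partial_\beta w-\tfrac12X^\alpha a(Dw,Dw).\tag{3.2}$$
This field lies in $W^{1,1}$. Because $a$ is symmetric,
$$\partial_\alpha\mathcal T^\alpha=Xw\,Lw+(\partial_\alpha X^\gamma)\,\partial_\gamma w\,a^{\alpha\beta}\partial_\beta w-\tfrac12\big((\partial_\alpha X^\alpha)a+Xa\big)(Dw,Dw).$$
The only derivative of $a$ that occurs is $Xa$. Hence $|\partial_\alpha\mathcal T^\alpha|\le C_A(|Lw|^2+|Dw|^2)$.

For $a=\bar a$ and $X=\partial_t$, we have $-2\mathcal T^0=|Dw|^2-M^2|\partial_1w|^2$. Therefore $-\mathcal T^0\asymp|Dw|^2$ when $\theta$ and $\eta$ are small.

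On $\Gamma$,
$$\mathcal T^1=Yw\,\partial_Nw+\theta\omega\big(\tfrac12a(Dw,Dw)-\partial_1w\,\partial_Nw\big).$$
Both $\partial_tw$ and $\partial_1w$ are $O(|Yw|+|\partial_Nw|+\eta|Dw|)$. So the bracket is at least $\frac14|Dw|^2-C(|Yw|^2+|\partial_Nw|^2)$. Using (3.1),
$$\mathcal T^1\ge\big(\tfrac\kappa2-C\theta\big)|Yw|^2+\big(\tfrac\theta4-C\eta^2\big)\omega|Dw|^2-C|Bw|^2.\tag{3.3}$$
Choose first $\theta$ and then $\eta$ so that both coefficients are positive.

Now integrate the divergence identity over $\bigcup_{\tau\le t}\{\tau\}\times\Omega_\tau$. The flux through the shrinking spherical boundary has the favourable sign when $C_0$ is large. Gronwall's inequality finishes the proof. ∎

From now on, $R=C_0+2$.

**Corollary 6.** Let $(\mathcal L,\Psi)$ be $\varepsilon$-close on $\mathcal B_R$. Consider two even solutions of (2.1) on $[0,1]\times\mathcal B_R$, with the same $f,g$, that satisfy (2.3). Suppose that $\varepsilon$ and their norms $\sup_t\|U\|_{W^{1,6}}$ are small. Then their difference $w$ satisfies
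$$\sup_t\|(w,Dw)(t)\|_{L^2(\mathcal B_1)}\le C\|(w,Dw)(0)\|_{L^2(\mathcal B_R)}.$$

*Proof.* Let $a,b,\zeta^\alpha$ be the averages of $\mathcal L_{pp},\Psi_{p'},\mathcal L_{p_\alpha z}$ along the segment between the two solutions. By parity, $a^{13}=b^3=0$ on $y_3=0$. After cutting off $a-\bar a$ and $b-\bar b$ outside $\mathcal B_{R-1}$, Lemma 5 applies.

We have $Lw=-\partial_\alpha(\zeta^\alpha w)+O(|w|+|Dw|)$ and $Bw=O(|w|)$. Both $\|wD\zeta\|_{L^2}\le\|D\zeta\|_{L^6}\|w\|_{L^3}$ and the $L^2$ norm of $w$ on $\Gamma$ are bounded by $C\|w\|_{H^1(\Omega_t)}$. Bound $\|w\|_{L^2}$ by integrating $\partial_tw$, and apply Gronwall's inequality. ∎

### 3.2 Weighted norms

Norms are now taken on a fixed bounded part of $\Omega$. There $\hat s=\min(s,1)$ is comparable to $s$. Constants do not depend on $\delta$ unless we say so. Define
$$\|F\|_{k,*}=\|F\|_{W^{k,6}}+\|\partial_2\nabla^kF\|_{L^6}+\|\hat s\,\nabla^{k+1}F\|_{L^6}.$$
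At a fixed time, define
$$\langle F\rangle=\|F\|_{1,*}+\sum_{k=1}^{m-3}\|\partial_t^kF\|_{W^{1,6}}+\|\partial_t^{m-2}F\|_{H^1},\qquad|||F|||=\langle F\rangle+\|\partial_t^{m-1}F\|_{L^2}.$$

As a function of $y_3$, $s$ satisfies $|s'|\le1$ and $|ss''|\le1$. Hence $\|s\|_{1,*}\le C$, and Sobolev embedding gives
$$\|F\|_{C^{1/2}}+\|\partial_2F\|_{C^{1/2}}+\|s\nabla F\|_{C^{1/2}}\le C\|F\|_{1,*}.\tag{3.4}$$

By (3.4), $\|\cdot\|_{1,*}$ is an algebra norm. Multiplication by $W^{1,6}$ functions preserves $W^{1,6}$, $H^1$ and $L^2$. Since $m\ge4$, Leibniz's rule shows that $|||\cdot|||$ is an algebra norm too. In the same way the chain rule gives, for small $|||U|||$,
$$|||H(t,y,s,U)|||\le C\|H\|_{C^{m-1}}.\tag{3.5}$$

Our main norm is $E(t)=|||U(t)|||$. It is equivalent to
$$\|u\|_{2,*}+\sum_{k=1}^{m-3}\|\partial_t^ku\|_{W^{2,6}}+\|\partial_t^{m-2}u\|_{H^2}+\|\partial_t^{m-1}u\|_{H^1}+\|\partial_t^mu\|_{L^2}.$$
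A bound on $E$ implies (2.3).

**Lemma 7.** Let $\bar A=(1-M^2)\partial_1^2+\partial_2^2+\partial_3^2$. Let $w\in W^{3,6}(\Omega)$ vanish outside a fixed ball. Suppose $\partial_1w=\psi$ on $\Gamma$, where $\psi$ is defined in $\Omega$. Then
$$\|w\|_{2,*}\le C\big(\|\bar Aw\|_{0,*}+\|\psi\|_{1,*}\big).$$

*Proof.* We use the standard Neumann estimate [10]:
$$\|w\|_{W^{k+2,q}}\le C\big(\|\bar Aw\|_{W^{k,q}}+\|\psi\|_{W^{k+1,q}}\big),\qquad1<q<\infty.\tag{3.6}$$
The usual lower-order term is removed by compactness, since the homogeneous problem has no nonzero solution of bounded support.

Take $q=6$. Apply (3.6) with $k=0$ to $w$ and $\partial_2w$. Apply it with $k=1$ to $\delta w$ and $y_3w$, using $\bar A(y_3w)=y_3\bar Aw+2\partial_3w$. Since $s\asymp|y_3|+\delta$, these four estimates give the claim. ∎

## 4. Existence for the model problem

**Proposition 8.** For each frozen pair there are $\varepsilon_1,C>0$, independent of the centre $y^*$, with the following property. Let $\varepsilon\le\varepsilon_1$, and let $(\mathcal L,\Psi)$ be $\varepsilon$-close on $\mathcal B_{4R}$. Let $(u_0,u_1)$ have $H^m\times H^{m-1}$ norm at most $\varepsilon$ on $Q\cap\mathcal B_{4R}$, and be compatible to order $m-2$ on both faces.

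Then (2.1), with $\delta=0$ and $f=g=0$, has an even solution with these data on $[0,1]\times\mathcal B_{2R}$, and $E\le C\varepsilon$. Locally in $\overline Q$ off the edge, $\|D^2u\|_{L^\infty}$ and $\|D^ku\|_{L^\infty_tL^2_y}$ for $k\le m$ are $O(\varepsilon)$.

*Proof.* If $\mathcal B_{4R}$ misses a face, we may translate it towards that face. So we may assume $|y^*|\le8R$.

Let $\chi$ be a cutoff supported in $\mathcal B_{4R}$ and equal to $1$ on $\mathcal B_{3R}$. Replace $\mathcal L$ by $\mathcal L^0+\chi(\mathcal L-\mathcal L^0)$, and do the same for $\Psi$.

We first solve problems with $\delta>0$, smooth coefficients, and smooth even data and forcing supported in $\mathcal B_{6R}$. We assume that $f$ is a polynomial in $t$ of degree at most $m-2$, and that
$$E(0)+\sup_t\Big(\sum_{k\le m-2}\|\partial_t^kf\|_{0,*}+\langle g\rangle\Big)+\|\partial_t^{m-1}g\|_{L^2((0,1)\times\Gamma)}\le C\varepsilon.\tag{4.1}$$
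By finite speed of propagation, small solutions vanish outside a fixed ball.

**Step 1: an estimate uniform in $\delta$.** Let $u\in\bigcap_kC^k([0,t_1];H^{m-k})$ be an even solution, with $t_1\le1$. Suppose $E_*=\sup E$ is small. We claim that
$$E_*\le C(\varepsilon+E_*^2).\tag{4.2}$$

*Space derivatives.* Write
$$\mathcal L_{p_\alpha}=\mathcal L^0_{p_\alpha}(0)+\bar a^{\alpha\beta}\partial_\beta u+\mathcal R^\alpha,\qquad\Psi=\bar b^0\partial_tu+\mathcal R^\Gamma .$$
By Taylor's formula, (3.5) and the algebra property, the $|||\cdot|||$ norms of $\mathcal R^\alpha$, $\mathcal R^\Gamma$ and $\mathcal L_z$ are $O(\varepsilon+E^2)$. Problem (2.1) reads
$$\bar Au=\partial_t^2u+2M\partial_1\partial_tu-\partial_\alpha\mathcal R^\alpha+\mathcal L_z+f,\qquad\partial_1u=\bar b^0\partial_tu+\mathcal R^\Gamma+g\ \text{ on }\Gamma.$$

Differentiate this $k$ times in $t$, and estimate in the following order:

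1. for $k=m-2$, use (3.6) in $H^2$;
2. for $k=m-3,\dots,1$, use (3.6) in $W^{2,6}$;
3. for $k=0$, use Lemma 7.

At each stage, the linear terms on the right are controlled by the earlier stages and the embedding $H^1\subset L^6$. With Poincaré's inequality we obtain
$$E\le C\big(\|D\partial_t^{m-1}u\|_{L^2}+\varepsilon+E^2\big).\tag{4.3}$$

*The top time derivative.* Put $a=\mathcal L_{pp}$ and $b=\Psi_{p'}$, evaluated along $u$. Then $|||(a-\bar a,b-\bar b)|||\le C(\varepsilon+E)$. By (3.4) and parity, Lemma 5 applies, with $A$ independent of $\delta$.

For $\tilde u=\partial_t^{m-2}u$ we have
$$\partial_t^{m-2}(\mathcal L_{p_\alpha})=a^{\alpha\beta}\partial_\beta\tilde u+F^\alpha,\qquad\partial_t^{m-2}(\Psi)=b\cdot D'\tilde u+F^\Gamma .$$
Each $F$ is a sum of terms $H(t,y,s,U)$ times a monomial in $\partial_tU,\dots,\partial_t^{m-3}U$. In each term, either $H=O(\varepsilon)$ in $C^2$ or the monomial has degree at least two.

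The norm $\|F\|_{W^{1,6}}+\|\partial_tF\|_{H^1}+\|\partial_t^2F\|_{L^2}$ is an algebra norm. It is $O(E)$ on each factor of the monomial. Therefore
$$\|\partial_tF\|_{H^1}+\|\partial_t^2F\|_{L^2}\le C(\varepsilon+E^2).\tag{4.4}$$

The function $\tilde u$ satisfies
$$L\tilde u=\partial_t^{m-2}(f+\mathcal L_z)-\partial_\alpha F^\alpha,\qquad B\tilde u=F^\Gamma+\partial_t^{m-2}g .$$
Let $\Delta_\tau$ be the forward difference quotient in time. Apply Lemma 5 to $w=\Delta_\tau\tilde u$, which is in $H^2$. The difference quotients of the right sides are controlled by (4.1), (4.4) and the bound on $|||\mathcal L_z|||$.

The two commutator terms are
$$\partial_\alpha\big((\Delta_\tau a^{\alpha\beta})\,\partial_\beta\tilde u(t+\tau)\big)\qquad\text{and}\qquad(\Delta_\tau b)\cdot D'\tilde u(t+\tau).$$
They are $O((\varepsilon+E_*)E_*)$ in $L^2(\Omega)$ and $H^1(\Omega)$ respectively. This follows from the bounds on $\partial_t(a,b)$ in $W^{1,6}$, on $\partial_t^2a$ in $L^6$, on $D\tilde u$ in $H^1$ and on $\partial_tD\tilde u$ in $L^2$.

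Letting $\tau\to0$ gives $\|D\partial_t^{m-1}u\|_{L^2}\le C(\varepsilon+E_*^2)$. Together with (4.3), this proves (4.2).

**Step 2: full regularity where $D^2u$ is bounded.** If $\delta>0$, consider any point of $\overline\Omega$. If $\delta=0$, consider a point of $\overline Q$ off the edge, and regard the wall as a Neumann boundary. In both cases the problem near the point has $C^{m+1}$ coefficients and at most one boundary face.

Suppose $E$ is small and $D^2u$ is bounded near the point. We claim that $D^\ell u\in L^\infty_tL^2_{\rm loc}$ for all $\ell\le m$.

Assume this up to an order $\ell$ with $2\le\ell<m$. Let $Z$ be a product of $\ell-1$ derivatives tangent to the face. We bound $D^2Zu$ in $L^2$ by descending induction on the number of time derivatives in $Z$. If $Z=\partial_t^{\ell-1}$, the bound is contained in $E$.

Otherwise write $Z=\partial_iZ_0$ with $\partial_i$ spatial. Apply $Z$ to the equation and to the boundary condition, with $\partial_i$ replaced by a difference quotient. Use the local $H^2$ estimate for the spatial operator $a^{ij}\partial_{ij}$ and the spatial part of the boundary operator. Their coefficients are Lipschitz and close to those of the Neumann problem for $\bar A$.

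The top-order terms with a time derivative involve $D\partial_tZu=\partial_iD(\partial_tZ_0u)$. The descending induction controls them.

The other terms in the equation, and in one derivative of the boundary data, are forcing terms or bounded multiples of
$$D^{j_1}u\cdots D^{j_r}u,\qquad2\le j_i\le\ell,\qquad\sum(j_i-1)\le\ell .$$
Factors with $j_i\le\max(2,\ell-2)$ are bounded. What remains is either one factor $D^\ell u\in L^2$, or at most two factors $D^{\ell-1}u\in L^6$. So these terms lie in $L^2$.

This controls all derivatives of order $\ell+1$ with at most two normal differentiations. The face is noncharacteristic, so the equation gives the others. This proves the claim.

If $f=g=0$ and both $E$ and $D^2u$ are $O(\varepsilon)$, then every term above is $O(\varepsilon)$. The resulting bounds are then $O(\varepsilon)$ as well.

**Step 3: existence for $\delta>0$.** We use the following classical theorem [11, Appendix], [12, Chapter 2].

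> Consider a smooth quasilinear symmetric hyperbolic system in a half-space of $\mathbb R^3$. Assume that the boundary is noncharacteristic and that the boundary condition is linear, homogeneous and maximal strictly dissipative. Assume also that, for large $|y|$, the system is independent of $(t,y)$ and has $0$ as a solution. Let $r\ge3$. Data in $H^r$, compatible to order $r-1$ and with values in a compact subset of the state space, give a unique solution in $\bigcap_kC^k([0,t_1];H^{r-k})$. It can be continued as long as its $H^r$ norm stays bounded and its values stay in a compact subset of the state space.

We reduce (2.1) to this form; compare [13]. Write the equation as $a^{\alpha\beta}\partial_{\alpha\beta}u=F(t,y,U)$, and let $X=\partial_t-\theta\partial_1$. For the unknown $(u,p)$ consider
$$Xu=X^\alpha p_\alpha,\qquad X^\gamma(a^{\alpha\beta}\partial_\alpha p_\beta-F)-a^{\gamma\beta}X^\alpha(\partial_\alpha p_\beta-\partial_\beta p_\alpha)=0 .$$

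After changing the sign of the last four equations, this system is symmetric. The matrix multiplying $\partial_\alpha$ has the quadratic form $X^\alpha u^2-2\mathcal T^\alpha(p)$, with $\mathcal T^\alpha$ as in (3.2). This form is positive definite for $\alpha=0$.

The outward boundary form is $\theta u^2+2\mathcal T^1(p)$. At the frozen state, the computation leading to (3.3), with $\omega=1$ and $\eta=0$, shows that it is positive definite on the hyperplane $p_1=\bar b\cdot p'$. For small $\theta$ it also takes negative values, because $p_0\,\bar a^{1\beta}p_\beta$ does.

The form therefore has signature $(4,1)$. So the boundary is noncharacteristic and the hyperplane is maximal. These properties persist near the frozen state. Using $p_1-\Psi-g$ as an unknown in place of $p_1$ makes the boundary condition linear and homogeneous. The theorem applies with $r=m-1$.

To return to (2.1), contract the last four equations with $a^{-1}X$. Since $a^{-1}(X,X)\ne0$, this gives $a^{\alpha\beta}\partial_\alpha p_\beta=F$. It follows that $X^\alpha(\partial_\alpha p_\beta-\partial_\beta p_\alpha)=0$, and hence $X(p-Du)=0$. Backward integral curves of $X$ stay in $\Omega$, so $p=Du$. Uniqueness makes $u$ even.

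By (4.2) and continuity, $E\le C\varepsilon$ as long as the solution exists in $[0,1]$. By (3.4), $|D^2u|\le C/\delta$. Step 2 then bounds the full $H^m$ norm by a constant depending on $\delta$ and on the smooth coefficients and forcing. So the solution exists on all of $[0,1]$.

**Step 4: piecewise smooth approximation of the data.** Here $\delta=0$ and we work on $Q$.

For $k\le m-2$, let $\mathcal P_k$ and $\mathcal G_k$ be the formal $k$-th time derivatives at $t=0$ of the two left sides of (2.1). They are functions of a jet $(u_0,\dots,u_m)\in\prod_iH^{m-i}(Q)$. By the Sobolev product rule, they take values in $H^{m-2-k}(Q)$ and $H^{m-1-k}(Q)$ respectively. They depend continuously on the jet and on $(\mathcal L,\Psi)\in C^{m+1}$.

Also, $\mathcal P_k$ equals $a^{00}u_{k+2}$ plus a function of $u_0,\dots,u_{k+1}$. So the given data determine a jet $(u_k)$ of size $O(\varepsilon)$ on $Q\cap\mathcal B_{4R}$. We compute this jet with the pair before it was cut off.

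Choose smooth symmetric pairs, indexed by $j$, that converge to $(\mathcal L,\Psi)$ in $C^{m+1}$. For $k\le m-2$, choose $u^j_k\in C^\infty(\overline Q)$, supported in $\mathcal B_{4R}$, with
$$\partial_3u_k^j=0\ \text{ on the wall},\qquad u_k^j\to\chi u_k\ \text{ in }H^{m-k}(Q).$$
To obtain them, extend across $y_1=0$ by a higher-order reflection, approximate, and remove the normal trace with a bounded lifting.

Put
$$f^j=\sum_{k\le m-4}\frac{t^k}{k!}\,\mathcal P_k(u_0^j,\dots,u^j_{k+2}).$$
Define $u^j_{m-1}$ and $u^j_m$ by requiring $\mathcal P_{m-3}=\mathcal P_{m-2}=0$. The new jet is smooth and of size $O(\varepsilon)$. The coefficients of $f^j$ are $O(\varepsilon)$ in $H^2(Q)\subset W^{1,6}(Q)$, and they tend to zero on $\mathcal B_{3R}$.

Let $\gamma^j$ be the list of traces of $\mathcal G_0,\dots,\mathcal G_{m-2}$ on $\Gamma^+=\Gamma\cap\{y_3>0\}$. It is $O(\varepsilon)$ in $\prod_kH^{m-3/2-k}(\Gamma^+)$. By compatibility, it tends to zero on $\mathcal B_{3R}$.

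The trace theorem gives bounded linear liftings, which preserve smoothness,
$$\prod_{k\le m-2}H^{m-3/2-k}(\Gamma^+)\longrightarrow H^{m-1}(\mathbb R\times\Gamma^+)\longrightarrow H^{m-1/2}(\mathbb R\times Q).$$
The first prescribes the time derivatives at $t=0$, and the second prescribes the boundary value. Call their composition $\mathcal E$.

Take three cutoffs:

- $\chi_1=1$ on $\mathcal B_{2R}$;
- $\chi_2=1$ on $\operatorname{supp}\chi_1$, with support in $\mathcal B_{3R}$;
- $\chi_3=1$ on $\mathcal B_{4R}$, with support in $\mathcal B_{5R}$.

Set
$$g^j=\chi_1\mathcal E(\chi_2\gamma^j)+(\chi_3-\chi_1)\mathcal E\gamma^j .$$
The initial time derivatives of $g^j$ on $\Gamma^+$ are $\gamma^j$, and $g^j\to0$ on $\mathcal B_{2R}$. For $k\le m-2$, the derivative $\partial_t^kg^j$ is $O(\varepsilon)$ in $C_tH^{m-1-k}(Q)$.

Thus the jet $(u_k^j)$ satisfies the equations with forcing $(f^j,g^j)$ to order $m-2$ at $t=0$. Moreover (4.1) holds on $Q$, uniformly in $j$.

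**Step 5: smoothing across the wall.** Fix $j$. Replace each of the functions $u_k^j,f^j,g^j$ by its value at $(y_1,y_2,s)$, with $\delta>0$. The results are smooth and even.

All these functions have the form $H(y,s)$, with $H$ smooth and independent of $\delta$. The same holds for the gradients of the new $u_k^j$ with $k\le m-2$. Indeed, the original $\partial_3u_k^j$ vanishes on the wall, and $s'=y_3/s$.

Consider the defects at $t=0$ in the $k$ times differentiated equations, for $k\le m-2$. The interior defects have the form $H_1(y,s)+s'H_2(y,s)$. The boundary defects have the form $H_3(y_2,y_3,s)$; extend them into $\Omega$ with a cutoff in $y_1$.

As $\delta\to0$, the defects tend to zero with all derivatives at each point with $y_3\ne0$. Since $|s'|\le1$ and $|ss''|\le1$, dominated convergence applies. It shows that the interior defects tend to zero in $\|\cdot\|_{0,*}$ and the boundary defects in $\|\cdot\|_{1,*}$.

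For the same reason, the norms in (4.1) converge to those of the even extensions with $\delta=0$.

Add to $f^j$ and $g^j$ the Taylor polynomials in $t$ formed from the defects. The problem is now exactly compatible to order $m-2$, and (4.1) holds for a sufficiently small $\delta=\delta_j\le1/j$. Step 3 gives solutions $u^j$ on $[0,1]$ with $E\le C\varepsilon$. We take $\delta_j$ small enough that the forcing still tends to zero on $\mathcal B_{2R}$.

**Step 6: the limit.** The functions $U^j$ are bounded in $W^{1,6}((0,1)\times\Omega)$. So a subsequence converges uniformly. The limit $u$ is even and solves (2.1) on $\mathcal B_{2R}$ with $\delta=0$ and $f=g=0$. It has the prescribed data there, and $E\le C\varepsilon$ by weak lower semicontinuity.

The derivatives $D^2u$ are weakly continuous in time with values in $L^6$. So the equation holds at every time, in the form
$$a^{ij}\partial_{ij}u=F,\qquad\|a\|_{C^{1/2}}\le C,\qquad\|F\|_{C^{1/2}}\le C\varepsilon.\tag{4.5}$$
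Here we used $\partial_tDu\in W^{1,6}$. We also used that the only term containing $\operatorname{sgn}y_3$ is multiplied by $\mathcal L_{p_3s}$, which vanishes on $y_3=0$.

Interior Schauder regularity [10] bounds $D^2u$ where $y_1>0$. Inequality (3.4) bounds it where $y_3\ne0$. Step 2 now gives the remaining assertions. ∎

## 5. Proofs of Theorems 1 and 2

**Proof of Theorem 1.** At each point of the closed initial downstream region, take the chart of Section 2. Scale it until Proposition 8 applies. Undoing the hodograph transformation gives a regular solution near that point, with the stated $H^m$ regularity. At upstream points the solution is $\Phi^-$.

For uniqueness, put both solutions in the chart centred at the given point and time. Under scaling, $U$ tends to zero uniformly on fixed balls. The $L^6$ norm of $D^2u$ gains a factor $\lambda^{1/2}$, and (2.3) is preserved. So Corollary 6 applies for small $\lambda$.

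It remains to glue the local solutions. Choose a locally finite family of their domains $O_i$, and open sets $O_i'\Subset O_i$ that cover the initial slice. Consider the points of $\bigcup O_i'$ near which all solutions whose $\overline{O_i'}$ contains the point agree. This set is open, and by uniqueness it contains the initial slice. The local solutions define a single solution on it. ∎

**Proof of Theorem 2.** With $x'=(x_1,x_2)$, use the global coordinates
$$(x',x_3)\mapsto(x',W(x'))+x_3\big(\chi(x_3)n(x')+(1-\chi(x_3))e_3\big),$$
where $\chi$ is a cutoff equal to $1$ near $0$. They are boundary normal coordinates near the wall, and they are $O(\varepsilon)$-close to the identity in $C^{m+3}$.

Perform the hodograph transformation globally, with $V=0$ and $\mu=q_--q_+$. The entries $\mathsf g^{13},\mathsf g^{23}$ vanish near the wall; reflect them in the same way as $\partial_3\Phi^-$. Finally, scale with $\lambda=c_+T$, so that the time interval becomes $[0,1]$.

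On every $\mathcal B_{4R}$, the pair is then $CT^{m+1}\varepsilon$-close to the frozen pair of the planar shock. The data have norm at most $CT^{m-1}\varepsilon$ there.

For small $\varepsilon_0$, Proposition 8 gives a solution on $[0,1]\times\mathcal B_{2R}$ for every centre. By Corollary 6, the restrictions of these solutions to the sets $\mathcal B_1$ agree on overlaps. They define a solution on all of $[0,1]\times Q$.

The estimates follow from Proposition 8. Uniqueness follows from Corollary 6, which also specifies the meaning of "small". ∎

## 6. Proof of Theorem 3

**(a)** On either side of the shock, differentiate $v\cdot\nabla d=0$ along the wall and in time. This gives
$$e\cdot\partial_nv=\mathrm{II}(e,v)\ \text{ for tangent vectors }e,\qquad\partial_n\partial_t\Phi=0 .$$
Hence $\partial_n\rho=-\rho\,\mathrm{II}(v,v)/c^2$.

At the edge, $n$ is tangent to the shock, so $\partial_nG=0$. On the other hand,
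$$\begin{aligned}\partial_nG&=\big[\partial_n\rho\,(\partial_t\varphi+v\cdot\nabla\varphi)\big]+[\rho\,\partial_nv]\cdot\nabla\varphi+[\rho v]\cdot\partial_n\nabla\varphi\\&=-\mu J\big[\mathrm{II}(v,v)/c^2\big]+2\mu\,\mathrm{II}(\nu,[\rho v])=-\mu\mathcal K .\end{aligned}\tag{6.1}$$
Thus $\mathcal K=0$.

**(b)** Work in an edge chart at a fixed time. All bounds below are locally uniform.

*The coefficient $\Psi_s$.* On the wall, before scaling, the tangential inverse metric satisfies $\partial_s\mathsf g^{ij}=2\,\mathrm{II}^{ij}$. The time derivative and the tangential derivatives of $\Phi^-$ have zero $s$-derivative there, and the normal velocities vanish.

So differentiating $G$ in $s$ at the edge gives the second line of (6.1), that is, $G_s=-\mu\mathcal K$. Since $\Psi_s=-G_s/G_{p_1}$, we have $|\Psi_s|\asymp|\mathcal K|$ on the edge.

*A gain of integrability.* Let $\psi$ be $\Psi$ evaluated along $u$. By (2.3), $|\nabla\psi|\le C+|b^3||\nabla^2u|$. By parity and (3.4),
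$$|b^3|\le C|y_3|^{1/2},\qquad|\nabla^2u|\le C/|y_3| .$$
Therefore $|\nabla\psi|\le C+C|\nabla^2u|^{1/2}\in L^{12}$.

Apply $W^{2,12}$ regularity [10] to (4.5) with the boundary condition $\partial_1u=\psi$. This gives $\nabla u\in C^{3/4}$, and hence $b^3\in C^{3/4}$.

*The boundary datum.* Now fix $y_2$ as well. On the half-line $y_1=0$, $y_3>0$,
$$\partial_3\psi=\Psi_s+\big(\Psi_{y_3}+\Psi_z\partial_3u+b^0\partial_3\partial_tu+b^2\partial_3\partial_2u\big)+b^3\partial_3^2u .$$
The first term is $C^{1/2}$. The bracket is $C^{1/2}$ and vanishes at $y_3=0$ by parity.

For the last term, note that $y_3\partial_3^2u$ is $C^{1/2}$ by (3.4). It vanishes on $y_3=0$, because $\partial_3^2u\in L^6$.

If $F_1\in C^{3/4}$ and $F_2\in C^{1/2}$ vanish at $0$, then $F_1F_2/y_3$ is $C^{1/4}$ and vanishes at $0$. Indeed, it is $O(y_3^{1/4})$, and its increment over a step $\tau\le y_3/2$ is
$$O\big(\tau^{3/4}y_3^{-1/2}+\tau^{1/2}y_3^{-1/4}+\tau y_3^{-3/4}\big)=O(\tau^{1/4}).$$

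Apply this with $F_1=b^3$ and $F_2=y_3\partial_3^2u$. Let a subscript $e$ denote values at $y_1=y_3=0$. Since $\psi$ is even, we obtain
$$\psi-(\Psi_s)_e\,|y_3|\in C^{1,1/4}\quad\text{on the line }y_1=0.\tag{6.2}$$

*Subtracting the singularity.* By parity, $a^{13}_e=0$. Put
$$S=\operatorname{Re}(\zeta^2\log\zeta),\qquad\zeta=\frac{y_1}{\sqrt{a_e^{11}}}+\frac{iy_3}{\sqrt{a_e^{33}}} .$$
Then $a_e^{11}\partial_1^2S+a_e^{33}\partial_3^2S=0$. On $y_1=0$ we have $\partial_1S=-\pi|y_3|/\sqrt{a_e^{11}a_e^{33}}$. Define
$$w=u+\pi^{-1}\sqrt{a_e^{11}a_e^{33}}\;(\Psi_s)_e\,S .$$

In (4.5), move the terms containing $\partial_2\nabla u\in C^{1/2}$ to the right side. Since $|\nabla^2S|\le C(1+|\log|\zeta||)$ and $|\nabla^3S|\le C/|\zeta|$, the product $(a-a_e)\nabla^2S$ is $C^{1/4}$.

So $w\in W^{2,6}$ solves an elliptic equation in $(y_1,y_3)$ with $C^{1/2}$ coefficients and a $C^{1/4}$ right side. By (6.2), its boundary datum $\partial_1w$ is $C^{1,1/4}$. Schauder regularity gives $w\in C^{2,1/4}$, uniformly in $t$ and $y_2$.

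Finally,
$$\nabla^2_{y_1,y_3}S=2\log|\zeta|\;\operatorname{diag}(1/a_e^{11},-1/a_e^{33})+O(1).$$
Hence $1+|D^2u|\asymp1+|\mathcal K|\log(1/|\zeta|)$.

The chart is bi-Lipschitz, and $1+|D^2\Phi|\asymp1+|D^2u|$. Since $\mathcal K$ is Hölder continuous along the edge, evaluating it at a nearest edge point changes the right side only by a bounded amount. ∎

## 7. Proof of Theorem 4

Fix a large integer $N$, and choose units with $c_+=1$. Let $\chi$ be an even cutoff equal to $1$ near $0$. Let $\beta$ be smooth and supported in $[-1,0]$, with $\beta(x_1)=e^{1/x_1}$ for $-\frac14<x_1<0$. Then $\beta''>0$ on that interval. Take
$$W=\varepsilon\,\beta(x_1)\chi(x_2).$$
The wall is flat for $x_1\ge0$, and $\partial_{x_2}W(x_1,0)=0$. We start the shock at $x_1=0$ and make it move onto the curved part.

**Upstream flow.** Prescribe $\Phi_0^-=q_-x_1$ and $\partial_n\Phi_0^-=0$ on the wall. The wall is noncharacteristic for the steady second-order equation. That equation therefore determines all higher normal derivatives.

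Let $\Phi_0^--q_-x_1$ be the resulting Taylor polynomial of degree $N$ in $x_3-W$, multiplied by $\chi(x_3-W)$. It is $O(\varepsilon)$ in every $C^k$, has compact support, and vanishes for $x_1\ge0$.

For the data $(\Phi_0^-,0)$, the formal time derivative of order $k\ge1$ vanishes on the wall to order at least $N-k$. So these data are compatible to as high an order as we wish.

Apply the proof of Theorem 2 without a shock, using the charts with $V=q_-e_1$ and $M=0$. On any prescribed time interval and for small $\varepsilon$, this gives a solution $\Phi^-$. The perturbation $\Phi^--q_-x_1$ is $O(\varepsilon)$ in as high a Sobolev norm as we wish. It has bounded support by Corollary 6, and it vanishes to high order on $\{t=0,\ x_1\ge0\}$.

**Downstream data.** Use the hodograph chart for the flat wall and the uniform upstream flow. Prescribe
$$u|_{y_1=0}=-\varepsilon t\,\chi(y_2)\chi(y_3).$$
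The condition $\partial_1u=\Psi^0(D'u)$ and the equation determine all derivatives $\partial_1^ku$ on $y_1=0$.

Take the Taylor polynomial of degree $N$ in $y_1$, multiply it by $\chi(y_1)$, and use its Cauchy data at $t=0$. These data are smooth, compactly supported and $O(\varepsilon)$. They are compatible to high order on the shock by construction. They are compatible on the flat wall because they are even in $y_3$.

The initial downstream region is $x_1\ge0$. There $W$ and $\Phi^--q_-x_1$ vanish to high order at $t=0$. So the data are also compatible for the curved wall and the upstream flow $\Phi^-$.

**Contradiction.** Suppose a solution is $H^4$ in space-time up to the edge, in physical or hodograph coordinates. Then it is $C^1$. For almost every $t$, it also has $\Phi(t)\in C^2$ and $\partial_t\Phi(t)\in C^1$.

The edge point with $x_2=0$ lies at $x_1=-\varepsilon t+o(t)$. For small $t>0$, the second fundamental form there is
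$$\mathrm{II}(e,e')=k_0(t)\,(e\cdot\mathbf t)(e'\cdot\mathbf t),\qquad k_0(t)\ne0,$$
where $\mathbf t$ is the unit tangent of the wall profile. By continuity, and since $\rho_+q_+=\rho_-q_-$,
$$\lim_{t\downarrow0}\frac{\mathcal K}{k_0(t)}=\rho_+q_+\Big(\frac{q_+^2}{c_+^2}-\frac{q_-^2}{c_-^2}\Big)+O(\varepsilon)<0 .$$
So $\mathcal K\ne0$ for all small $t>0$. This contradicts Theorem 3(a).

Now fix a background satisfying the second condition in (1.3), and fix the parameters $s_0,T,\eta$ of [1]. For large $N$ and small $\varepsilon$, these data satisfy every hypothesis of Theorem 2.1 of [1], and its conclusion fails. ∎

Theorem 2 does apply to these data. By Theorem 3(b), the solution has a logarithmic singularity for all small $t>0$.

The gap in [1] lies in its linear Theorem 3.1. Even for constant coefficients, a $C^2$ function with $\partial_3w=0$ on the wall and $b_0\partial_tw+b_1\partial_1w=g$ on the shock must have $\partial_3g=0$ on the edge at all times. This is not assumed there. The solution constructed in [1] is $H^2$, and the higher-order estimates are only a priori estimates.
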